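\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\code}{\mathbf{code}}
\newcommand{\app}{$\spadesuit$}

\title{Linear-time canonization and isomorphism test\\ for graphs of bounded treewidth or clique-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that graphs of bounded treewidth can be canonized, and hence tested for isomorphism, in linear time. The algorithm is deterministic and takes time $f(k)\cdot n$ on $n$-vertex graphs of treewidth $k$, for a computable function $f$. This answers a question of Lokshtanov, Pilipczuk, Pilipczuk and Saurabh.

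The result is a special case of a theorem about clique-width. From a $k$-expression of a graph $G$ we compute, in time $f(k)\cdot n$:
\begin{itemize}
\item a canonical ordering of the vertices of $G$;
\item an isomorphism-invariant word of at most $f(k)\cdot n$ integers that determines $G$.
\end{itemize}
It follows that graphs of clique-width or rank-width $k$ with $m$ edges, given without an expression, can be canonized in time $f(k)\cdot n^{1+o(1)}+\Oh(m)$. The best published bound for these graphs is $n^{\Oh(k)}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \textsc{Graph Isomorphism} problem asks whether two given graphs differ only in the names of their vertices. Babai~\cite{Babai16} solved it in quasipolynomial time, and a recent preprint of Hajiaghayi and JafariRaviz~\cite{HJ26} lowers the bound to $n^{\Oh(\log n)}$. Polynomial algorithms exist for many restricted classes, but few of them are known to be optimal. The classic examples are the linear-time tests for trees~\cite{AHU74} and for planar graphs~\cite{HW74}.

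Graphs of bounded treewidth are a natural next candidate, since a large number of problems can be solved on them in linear time. Their isomorphism problem has been much more resistant. The reason is that two isomorphic graphs may come with tree decompositions that look nothing alike. Bodlaender~\cite{Bodlaender90} gave an $\Oh(n^{k+4.5})$ algorithm for treewidth $k$, and Arnborg and Proskurowski~\cite{AP92} obtained near-linear time for $k\leq 3$. Fixed-parameter tractability was established only in 2014, when Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS17} gave a canonization algorithm with running time $2^{\Oh(k^5\log k)}\cdot n^5$. They asked whether the dependence on $n$ can be made quadratic or linear. Later work improved the dependence on $k$~\cite{GNSW20,Wiebking20}, reduced the space to logarithmic~\cite{ES17}, and extended the result to graphs with an excluded minor~\cite{LPPS22}. To our knowledge, the question of linear time has remained open.

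Less is known about clique-width~\cite{CO00}, the counterpart of treewidth for dense graphs. A \emph{$k$-expression} builds a graph whose vertices carry one of $k$ tags. The allowed operations are creating a vertex, taking a disjoint union, changing one tag into another, and adding all edges between two distinct tags. The \emph{clique-width} of a graph is the least $k$ for which it has such an expression. Bounded treewidth implies bounded clique-width, and bounded clique-width is equivalent to bounded rank-width~\cite{OS06}. Grohe and Schweitzer~\cite{GS15} found the first polynomial isomorphism test for every fixed rank-width $k$, and Grohe and Neuen~\cite{GN23} improved the running time to $n^{\Oh(k)}$.

\paragraph*{Our results.} We answer the question of Lokshtanov et al. An algorithm computes a \emph{canonical ordering} if it orders the vertices of its input so that, for any two isomorphic inputs, the order-preserving bijection is an isomorphism. All our results allow vertex colours from $\{1,\ldots,n\}$, and $f$ always denotes a computable function.

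\begin{theorem}\label{thm:tw}
There is a deterministic algorithm that takes an integer $k$ and an $n$-vertex graph $G$, runs in time $f(k)\cdot n$, and returns a canonical ordering of $G$ or correctly reports that the treewidth of $G$ exceeds $k$. In particular, isomorphism of graphs of treewidth at most $k$ can be decided in time $f(k)\cdot n$.
\end{theorem}

For dense graphs we obtain almost linear time.

\begin{theorem}\label{thm:rw}
There is a deterministic algorithm that takes an integer $k$ and a graph $G$ with $n$ vertices and $m$ edges, runs in time $f(k)\cdot n^{1+o(1)}+\Oh(m)$, and returns a canonical ordering of $G$ or correctly reports that the rank-width of $G$, and hence its clique-width, exceeds $k$.
\end{theorem}

The only superlinear step in Theorem~\ref{thm:rw} is finding an expression. Both theorems follow from the next one, whose running time does not depend on the number of edges. As usual, we assume that an expression has no redundant operations, so that its length is linear in $n$ for fixed $k$.

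\begin{theorem}\label{thm:main}
There is a deterministic algorithm that takes a $k$-expression of an $n$-vertex graph $G$, runs in time $f(k)\cdot n$, and returns an ordering of $V(G)$ together with a word. The word determines the ordered graph and depends only on $k$ and the isomorphism type of $G$.
\end{theorem}

The function $f$ grows very fast. For treewidth, our dependence on $k$ is much worse than that of~\cite{LPPS17}.

\paragraph*{Our techniques.} The algorithm of~\cite{LPPS17} fixes a starting vertex and decomposes the graph from the top down. Trying all starting vertices already costs a factor of $n$, so we work from the bottom up. We keep a partition of the vertices into parts, each labelled with a description of the piece of the input that it stands for. One round merges groups of parts, takes time linear in the number of parts, and reduces that number by a constant factor. This is the plan of Hopcroft and Wong~\cite{HW74} and of reduction algorithms for treewidth~\cite{ACPS93,BF01}. Replacing pieces that have already been canonized is also central to~\cite{LPPS22}. The difficulty is that the candidates for merging overlap, and that we may not choose among them arbitrarily.

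We avoid the choice by merging overlapping candidates all at once. A candidate, called a \emph{tight set}, is a set of boundedly many parts whose cut has small rank, and in which no large subset has a cut of smaller rank. By submodularity, a set that contains a large portion of a tight set can absorb the rest of it at no cost. Hence the union of a connected family of overlapping tight sets again has a cut of small rank, and contracting it does not increase the width. The last property is that of the titanic sets of Robertson and Seymour~\cite{GM10}, which Hlin\v{e}n\'y and Oum~\cite{HO08} used for rank-width.

These unions can be arbitrarily large, so we need to understand their structure. If many small sets can be added independently to one set, then Ramsey's theorem shows that many of them are interchangeable. Such \emph{twins} are handled separately, by sorting. In their absence we prove that each union either has a bounded invariant set of starting points, from which it can be swept in small steps, or has the shape of a ring. Similar alternatives appear in the theory of crossing separations~\cite{CE80,OSW04} and for vertex-transitive graphs~\cite{DM11}.

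A ring has linearly many starting points. It cannot be treated as a cyclic string, because its blocks have automorphisms that interact over long distances. However, if all windows of length $r$ are isomorphic, then there are only boundedly many windows of length $2r$. A theorem of Morse and Hedlund~\cite{MH38} then shows that the first difference between windows is periodic with a bounded period. So the difference can be found by reading the ring from boundedly many positions. We use it to halve the ring by cutting at local minima, as in~\cite{MSU97}.

\paragraph*{Organization of the paper.} Section~\ref{sec:prelims} fixes the notation and the basic tools. Section~\ref{sec:rings} treats chains and rings. Sections~\ref{sec:twins} and~\ref{sec:tight} construct the two kinds of sets that we contract. Section~\ref{sec:canon} proves the three theorems above, and Section~\ref{sec:conc} lists open problems. One lemma on data structures, marked with (\app), uses standard methods and is proved in the appendix.

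\section{Preliminaries}\label{sec:prelims}

Graphs are finite, simple and undirected. We use the word RAM with words of logarithmic length. Until Section~\ref{sec:cors} an integer $k\geq 1$ is fixed. The notation $\Oh(\cdot)$ hides factors computable from $k$, and \emph{bounded} means $\Oh(1)$. We use two standard facts. Words of total length $\Oh(n)$ over integers of size $\Oh(n)$ can be sorted in time $\Oh(n)$~\cite{AHU74}. Lowest common ancestors in a tree can be found in constant time after linear preprocessing~\cite{HT84}.

\paragraph*{Cuts and classes.} The \emph{order} $\lambda(X)$ of a set $X\subseteq V(G)$ is the rank over $\mathbb{Q}$ of the adjacency submatrix with rows $X$ and columns $\overline{X}=V(G)\setminus X$. The function $\lambda$ is symmetric and submodular~\cite{OS06,OSV14}:
\[
\lambda(X)=\lambda(\overline X),\qquad \lambda(X\cup Y)+\lambda(X\cap Y)\leq\lambda(X)+\lambda(Y).
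\]
In particular, each of $X\cup Y$, $X\cap Y$ and $X\setminus Y$ has order at most $\lambda(X)+\lambda(Y)$.

Two vertices of $X$ are in the same \emph{class} of $X$ if they have the same neighbours outside $X$. There are at most $2^{\lambda(X)}$ classes. If $X$ and $Y$ are disjoint, then a class of $X$ and a class of $Y$ are joined by all possible edges or by none. Moreover, each class of $X\cup Y$ is a union of classes of $X$ and of $Y$.

\paragraph*{Decorated graphs.} Our algorithm works with the following objects.

\begin{definition}[\bf decorated graph]
A \emph{decorated graph} is a graph together with a partition of its vertices into independent sets of bounded size, called \emph{parts}, and an integer \emph{label} for every ordering of every part. Isomorphisms must preserve edges, parts and labels.
\end{definition}

From now on $n$ denotes the number of parts, and labels are positive integers of size $\Oh(n)$. If $X$ is a set of parts, then $|X|$ is the number of its parts and $V(X)$ is their union. The order of $X$, the classes of $X$ and the decorated graph $G[X]$ are those of $V(X)$.

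\begin{definition}[\bf decomposition]\label{def:dec}
Let $T$ be a rooted binary tree whose leaves are the parts of $G$. Every edge of $T$ splits the parts into two \emph{sides}. We call $T$ a \emph{decomposition} if the sides of every edge have order at most $2k$, and have order at most $k$ whenever both contain at least two parts.
\end{definition}

We say that $G$ is \emph{presented} if its parts have at most $4^k$ vertices and it is given by its labels and a decomposition annotated as follows. The set of vertices below each node is divided into at most $4^k$ numbered groups, each contained in one class of this set. A leaf records the group of each of its vertices. An inner node records which groups of one child are adjacent to which groups of the other. It also records, for each group of a child, a group of its own that contains it. The annotations come from a bounded alphabet and determine all edges of $G$.

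A $k$-expression of a coloured graph yields a presented decorated graph in linear time. The parts are single vertices labelled by their colours, and the inner nodes are the union operations. The groups are given by the tags, and a pass from the root determines which tags eventually become adjacent. Every side has order at most $k$, because the corresponding matrix has at most $k$ distinct rows.

\paragraph*{Two tools.} Let $G$ be presented. The first tool is a theorem of Flum, Frick and Grohe.

\begin{lemma}[\cite{FFG02}]\label{lem:mso}
For a fixed formula of monadic second-order logic, all assignments that satisfy it in a tree annotated over a fixed finite alphabet can be listed in time linear in the size of the tree plus the size of the output. The hidden constant is computable from the formula and the alphabet.
\end{lemma}

A vertex of $G$ is specified by a leaf and a bounded index. Adjacency and the left-to-right order of the leaves are definable in the annotated tree. Hence Lemma~\ref{lem:mso} applies to every first-order property of the partitioned graph that ignores the labels. The statement that a given bounded set of parts has order at most $j$ is such a property, as it forbids finitely many submatrices.

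The second tool computes the classes of sets that need not be related to the decomposition.

\begin{lemma}[\app]\label{lem:summary}
After $\Oh(n)$ preprocessing, adjacency in $G$ can be tested in time $\Oh(1)$. Moreover, sets of parts of bounded order can be represented by records of bounded size, called \emph{summaries}, that list their classes and support the following operations in time $\Oh(1)$:
\begin{enumerate}[(i)]
\item create a summary of a single part, and report the class of each of its vertices;
\item from summaries of disjoint sets $X$ and $Y$, create a summary of $X\cup Y$, and report the adjacencies between the old classes and the new class containing each of them.
\end{enumerate}
\end{lemma}

Suppose that a set $K$ is built by adding boundedly many parts at a time, and that all intermediate sets have bounded order. Then we obtain a summary of $K$ in time $\Oh(|K|)$, and a backward pass gives the class of every vertex.

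\paragraph*{Encodings and invariance.} An \emph{encoding} of a decorated graph, possibly with vertex colours, is an ordering of its vertices together with a word from which the ordered decorated graph and the colours can be reconstructed. We use several formats of words, and an initial symbol tells them apart.

Let $K$ be a set of parts of bounded order and let $o$ be an ordering of its classes. We write $G[K,o]$ for $G[K]$ with every vertex coloured by the position of its class in $o$. To \emph{encode} $K$ means to compute a summary of $K$ and, for every $o$, an encoding of $G[K,o]$. The word of this encoding, denoted $\code(K,o)$, must consist of $\Oh(|K|)$ integers of size $\Oh(n)$.

An object computed from $G$ is \emph{invariant} if every isomorphism $\psi\colon G\to G'$ maps it to the object computed from $G'$, whatever decompositions are given. For a family of encoded sets we also require that $\code(\psi(K),\psi(o))=\code(K,o)$. The summaries and the vertex orderings need not be invariant.

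\paragraph*{Contraction.} Let $\K$ be a family of disjoint encoded sets. We add every remaining part to $\K$ as a set of its own, and encode it by taking the least explicit description over all orderings of its vertices. The \emph{dictionary} is the sorted list of the distinct words $\code(K,o)$.

The decorated graph $G/\K$ has one part for each $K\in\K$, whose vertices are the classes of $K$. Classes of different sets are adjacent in $G/\K$ if they are adjacent in $G$. The label of an ordering $o$ of the classes of $K$ is the position of $\code(K,o)$ in the dictionary. The dictionary and the labels are found by sorting in time $\Oh(n)$, and the new labels have size $\Oh(|\K|)$. Contraction does not change the order of a union of members of $\K$, since it only removes repeated rows and columns.

\begin{lemma}\label{lem:contract}
Contraction has the following properties.
\begin{enumerate}[(i)]
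\item If the encoded family $\K$ is invariant, then so are the dictionary and $G/\K$.
\item If $G/\K$ and $G'/\K'$ have the same dictionary, then every isomorphism between them is induced by an isomorphism from $G$ to $G'$.
\item An encoding of $G/\K$ yields in time $\Oh(n)$ an encoding of $G$, whose word is the dictionary followed by the word of $G/\K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Property (i) is immediate. For (ii), choose an ordering $o$ of the classes of each $K$, and let $(K',o')$ be the image of $(K,o)$. The two labels are equal, and hence so are the words. Thus the order-preserving bijection between the two encodings is an isomorphism from $G[K,o]$ to $G'[K',o']$. The union of these bijections also preserves the edges between different sets, because these depend only on classes.

For (iii), list the sets $K$ according to their first vertices in the ordering of $G/\K$. This ordering induces an ordering $o$ of the classes of each $K$, and we order $V(K)$ by the encoding of $G[K,o]$. The word of $G/\K$ gives the label of $o$ and the adjacencies between classes. The dictionary then gives each ordered $G[K,o]$.
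\end{proof}

The next condition will guarantee that $G/\K$ still has a decomposition.

\begin{definition}[\bf anchor]
An \emph{anchor} of a set $K$ of parts is a bounded set $A\subseteq K$ with $|A|\geq 4$ such that $\lambda(X\cup K)\leq\lambda(X)$ for every set $X$ of parts with $\lambda(X)\leq k$ and $|X\cap A|\geq |A|/3$.
\end{definition}

A \emph{reduction} of $G$ is an invariant family of disjoint encoded sets, each given with an anchor. The anchors need not be invariant. Our goal is a reduction that covers a constant fraction of the parts. In Sections~\ref{sec:rings}--\ref{sec:tight}, $G$ is a presented decorated graph, preprocessed as in Lemma~\ref{lem:summary}.

\section{Chains and rings}\label{sec:rings}

A \emph{chain} is a sequence $(X_1,\ldots,X_m)$ of disjoint, nonempty, bounded sets of parts, called \emph{blocks}, such that every prefix $Y_i=X_1\cup\ldots\cup X_i$ has bounded order. Its vertices may be coloured with boundedly many colours. Two chains are \emph{equivalent} if some colour-preserving isomorphism between their unions maps the blocks to the blocks in order, and maps the classes of one union to the classes of the other.

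Such an isomorphism also preserves the classes of every set $Z$ of consecutive blocks. Indeed, two vertices are in the same class of $Z$ exactly when they are in the same class of $Y_m$ and have the same neighbours in $Y_m\setminus Z$.

Chains are handled by dynamic programming, much as graphs of bounded distance width are in~\cite{YBFT99}.

\begin{lemma}\label{lem:chain}
Given a chain with $m$ blocks, one can compute in time $\Oh(m)$ an encoding of its coloured union. The word consists of $m$ letters, each a bounded tuple of integers, and has the following properties.
\begin{enumerate}[(i)]
\item Two chains have the same word if and only if they are equivalent. In that case the order-preserving bijection witnesses the equivalence.
\item The word of $(X_1,\ldots,X_i)$ is a prefix of the word of $(X_1,\ldots,X_m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that we choose, for every $i$, an ordering of $V(X_i)$ and an ordering of the classes of $Y_i$. With respect to these orderings, let the $i$-th letter list:
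\begin{itemize}
\item the edges, parts, labels and colours of $G[X_i]$;
\item the adjacencies between the vertices of $X_i$ and the classes of $Y_{i-1}$;
\item the class of $Y_i$ that contains each vertex of $X_i$ and each class of $Y_{i-1}$.
\end{itemize}
The resulting word determines the ordered union, its blocks and its classes. Equivalent chains admit the same set of words. We take the lexicographically least one, which gives (i). Every choice for a prefix extends to the whole chain, which gives (ii).

To find the least word, process the blocks in turn using Lemma~\ref{lem:summary}. After step $i$, store every ordering of the classes of $Y_i$ that can be reached with the least word of length $i$, together with one last step that reaches it. The next letter depends on earlier choices only through this ordering, so each step takes time $\Oh(1)$. The vertex ordering is recovered by following the stored steps backwards.
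\end{proof}

A \emph{ring} is a cyclic sequence $(X_i)_{i\in\mathbb{Z}_m}$ of disjoint, nonempty, bounded blocks in which every union of consecutive blocks has bounded order. A ring comes with an ordering of the classes of its whole union, and every vertex is coloured by the position of its class. An \emph{isomorphism of rings} is a colour-preserving isomorphism between the unions that maps each $X_i$ to $X'_{i+z}$, for some fixed $z$. It preserves the classes of every set of consecutive blocks, since the colours account for all neighbours outside the ring.

\begin{lemma}\label{lem:ring}
Given a ring with $m$ blocks and labels of size $\Oh(m)$, one can select a block in time $\Oh(m)$ so that the following holds. If two rings are isomorphic, then some isomorphism between them maps the selected block to the selected block.
\end{lemma}
\begin{proof}
Let $C=\Oh(1)$ bound the number of classes of any union of consecutive blocks, and let $D=2^{C^2}(2C)^{2C}$. For $r\leq m$, let $w_r(i)$ be the word of the chain $(X_i,\ldots,X_{i+r-1})$. We call this chain a \emph{window}, and we view $w_r$ as a cyclic sequence indexed by $i$. If $m<2D$, we select an $i$ that minimizes $w_m(i)$. Assume from now on that $m\geq 2D$.

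\begin{claim}\label{cl:glue}
If $w_r$ and $w_{r'}$ are constant and $r+r'\leq m$, then $w_{r+r'}$ takes at most $D$ values.
\end{claim}
\begin{proof}
Fix reference windows of lengths $r$ and $r'$. A window of length $r+r'$ consists of two windows, which we identify with the reference ones. It is then determined by the adjacencies between their classes and by the way in which these classes merge. There are at most $2^{C^2}$ possibilities for the former and $(2C)^{2C}$ for the latter.
\end{proof}

\begin{claim}\label{cl:period}
If $D\leq r\leq m/2$ and $w_r$ is constant, then the least period of $w_{r+1}$ is at most $D$.
\end{claim}
\begin{proof}
The value $w_{2r}(i)$ determines $w_{r+1}(i),\ldots,w_{r+1}(i+r-1)$. By Claim~\ref{cl:glue}, the sequence $w_{r+1}$ therefore has at most $D$ distinct factors of length $r$. By the theorem of Morse and Hedlund~\cite{MH38}, a sequence with least period $q$ has at least $\min(q,r+1)$ such factors. As $r+1>D$, we get $q\leq D$.
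\end{proof}

We look for the least $r$ with $D\leq r\leq\lfloor m/2\rfloor+1$ for which $w_r$ is not constant. First compute all values of $w_D$, in time $\Oh(m)$. If they are equal, compute $w_m(1),\ldots,w_m(2D)$, again in time $\Oh(m)$. By Lemma~\ref{lem:chain}(ii), these words contain $w_r(1),\ldots,w_r(2D)$ for every $r$. By Claim~\ref{cl:period} and induction, the $r$ we look for is the first length in the given range at which these $2D$ words disagree. Their prefixes of length $r$ differ only in the last letter, so they can be compared in time $\Oh(1)$. The least period of $w_r$ is at most $D$, and by the theorem of Fine and Wilf~\cite{FW65} it equals the least period of its first $2D$ values. Hence we know all of $w_r$.

\paragraph*{Case 1: there is no such $r$.} Apply Claim~\ref{cl:glue} to the lengths $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$. It shows that $w_m$ takes at most $D$ values. We have $w_m(i)=w_m(i')$ exactly when some automorphism of the ring maps $X_i$ to $X_{i'}$. So the values correspond to the cosets of a subgroup of $\mathbb{Z}_m$ of index at most $D$, and all of them occur among $w_m(1),\ldots,w_m(D)$. We select a position with the least value.

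\paragraph*{Case 2: $r$ exists.} Divide $w_r$ into maximal runs of equal values. Cut the ring in front of every run whose value is smaller than the values of the preceding run and the following run. There is at least one cut, and no two cuts are at consecutive positions. So we obtain at most $m/2$ intervals, and they are preserved by isomorphisms of rings.

Encode every interval by Lemma~\ref{lem:chain}, once for each ordering of its classes, and contract it to a single part. Only the ring is processed here, so this takes time $\Oh(m)$. Each new vertex inherits the common colour of its members. The result is a ring with $m'\leq m/2$ blocks, each with at most $C$ vertices, and with labels of size $\Oh(m')$. The classes of its windows correspond to the classes of the underlying old windows. Thus $C$ is unchanged, and we can go on computing classes from the summaries of the intervals in $G$. We recursively select a new block and return the first old block of its interval.

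Isomorphic rings yield the same dictionary and isomorphic contracted rings. By induction, some isomorphism of the contracted rings matches the selected blocks. It lifts to the original rings as in Lemma~\ref{lem:contract}(ii). By Lemma~\ref{lem:chain}(i), the lift respects the old blocks within each interval, so it matches the returned blocks. Since $m$ halves in every call, the total time is $\Oh(m)$.
\end{proof}

\section{Taming twins}\label{sec:twins}

The definitions in this section ignore labels. Two disjoint nonempty sets of parts $P$ and $Q$ are \emph{twins} if there is an involution of $V(G)$ that preserves edges and parts, exchanges $V(P)$ with $V(Q)$, and fixes every other vertex. We call this involution a \emph{swap}.

\begin{definition}[\bf abundant set]
Let $c(p)=6k\cdot 2^p$. A nonempty set of parts $P$ is \emph{abundant} if it has at least $c(|P|)$ pairwise disjoint twins. An inclusion-wise minimal abundant set is a \emph{petal}.
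\end{definition}

The first lemma explains where abundant sets come from.

\begin{lemma}\label{lem:ramsey}
For every $p$ there is a number $\nu(p)$, computable from $p$ and $k$, with the following property. Suppose that we are given $\nu(p)$ disjoint nonempty sets, each of at most $p$ parts, and that every union of them has order at most $8k$. Then one of them is abundant.
\end{lemma}
\begin{proof}
Enumerate the vertices of each set. By the pigeonhole principle and Ramsey's theorem, if $\nu(p)$ is large enough then we can keep sets $P_1,\ldots,P_q$, for any prescribed $q$, that satisfy two conditions. First, the enumerations $x_i^1,x_i^2,\ldots$ of the sets $V(P_i)$ identify all the partitioned graphs $G[P_i]$. Second, for $i<i'$ the adjacency of $x_i^a$ and $x_{i'}^b$ is a value $\beta(a,b)\in\{0,1\}$ that does not depend on $i$ and $i'$.

Suppose that $\beta(a,b)=1$ and $\beta(b,a)=0$. Take the rows $x_i^a$ with $i$ odd and the columns $x_{i'}^b$ with $i'$ even. They contain a triangular matrix of rank $\lfloor q/2\rfloor$. For large $q$ this contradicts the bound on the order of the union of the odd-numbered sets. Hence $\beta$ is symmetric.

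The set $P_1\cup\ldots\cup P_q$ has at most $2^{8k}$ classes. So for large $q$ there are $c(p)+1$ indices $i$ for which the vertices $x_i^1,x_i^2,\ldots$ lie in the same sequence of classes. For any two such indices $i$ and $i'$, exchanging every $x_i^a$ with $x_{i'}^a$ is a swap.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Distinct petals of the same size are disjoint.
\end{lemma}
\begin{proof}
Suppose that $P\neq P'$ are petals of size $p$ and that $R=P\cap P'$ is nonempty. Then $|R|<p$. Among $c(p)$ disjoint twins of $P$, at least $c(p)-p\geq c(|R|)$ avoid $P'$. Let $Q$ be one of them, with swap $\sigma$. We show that the map which acts as $\sigma$ on $V(R\cup\sigma R)$ and fixes all other vertices is a swap. It follows that $R$ is abundant, contrary to the minimality of $P$.

Since $\sigma$ is a swap, it suffices to consider $x\in V(R)$ and $y\in V(P\cup Q)\setminus V(R\cup\sigma R)$, and to show that $y$ is adjacent to $x$ if and only if it is adjacent to $\sigma x$. As $c(p)>2p$, some twin of $P'$ avoids $P\cup Q$. Let $\sigma'$ be the corresponding swap. Then $\sigma'$ fixes $y$ and $\sigma y$, while $\sigma$ fixes $x'=\sigma'x$. Applying $\sigma',\sigma,\sigma',\sigma$ in turn gives
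\[
(x,y)\mapsto(x',y)\mapsto(x',\sigma y)\mapsto(x,\sigma y)\mapsto(\sigma x,y),
\]
and every step preserves adjacency.
\end{proof}

\begin{theorem}\label{thm:twins}
For every bounded $p$, one can compute in time $\Oh(n)$ a reduction of $G$ that covers all petals of size $p$.
\end{theorem}
\begin{proof}
A twin of a petal is again a petal, being its image under a swap. Being equal or twins is an equivalence relation on the petals of size $p$. Indeed, let $P,Q,Q'$ be distinct petals, let $\sigma$ swap $P$ with $Q$, and let $\sigma'$ swap $Q$ with $Q'$. The three sets are disjoint by Lemma~\ref{lem:disjoint}, so $\sigma\sigma'\sigma$ swaps $P$ with $Q'$. The reduction consists of the unions of the equivalence classes. These unions are disjoint and form an invariant family.

Being a petal of size $p$ is a first-order property, and there are at most $n$ such petals. By Lemma~\ref{lem:mso} we can list them in time $\Oh(n)$, each together with the leftmost equivalent petal and, if the two differ, a swap between them.

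Consider one union $K=P_1\cup\ldots\cup P_q$, where $q>c(p)$. For $x\in V(P_1)$ let $x_1=x$, and let $x_i$ be the image of $x$ under the chosen swap of $P_1$ and $P_i$. These swaps generate all permutations of the indices. Hence the neighbours of $x_i$ outside $K$ do not depend on $i$, and neither does the adjacency of $x_i$ and $y_i$. For $i\neq i'$, the adjacency of $x_i$ and $y_{i'}$ is a symmetric function $\beta(x,y)$. In particular, every union of some of the $P_i$ has bounded order, so we can compute a summary of $K$ in time $\Oh(|K|)$.

\paragraph*{An anchor.} Let $\emptyset\neq R\subsetneq P_1$, and let $R_i$ be the copy of $R$ in $P_i$. If exchanging only $R_1$ and $R_2$ were a swap, then by symmetry all the $R_i$ would be twins and $R$ would be abundant. So there are $x\in V(R)$ and $y\in V(P_1\setminus R)$ whose adjacency differs from $\beta(x,y)$. The submatrix with rows $x_i$ and columns $y_i$, over any $k+1$ indices $i$, is then the identity matrix or its complement. Both are nonsingular over $\mathbb{Q}$. Thus a set $X$ of order at most $k$ satisfies $X\cap P_i=R_i$ for at most $k$ indices. Summing over $R$, we see that $X$ splits at most $k2^p$ of the petals.

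Let $A$ contain one part from each of $3k2^p+3$ petals. If $\lambda(X)\leq k$ and $X$ contains a third of $A$, then $X$ contains a whole petal. Every vertex of $K$ has the same neighbours outside $K$ as its copy in that petal. So after repeated rows are removed, the matrix defining $\lambda(X\cup K)$ is a submatrix of the one defining $\lambda(X)$. Hence $A$ is an anchor of $K$.

\paragraph*{The encoding.} Say that $x_i$ and $y_{i'}$ have the same \emph{role} if they are in the same class of $K$ and $\beta(x,\cdot)=\beta(y,\cdot)$. Equivalently, they have the same neighbours outside $P_i\cup P_{i'}$. So the partition into roles does not depend on the chosen swaps. There are boundedly many roles, and they determine all edges between different petals.

Fix an ordering $o$ of the classes of $K$ and an ordering of the roles. For each $i$, take the least explicit description of $G[P_i]$, including labels and roles, over all orderings of $V(P_i)$. Form a word that lists the class of each role, the function $\beta$ on roles, and the sorted descriptions of the petals. It encodes $G[K,o]$. Let $\code(K,o)$ be the least such word over all orderings of the roles. This word is invariant. The descriptions for all sets $K$ are sorted together, so the total time is $\Oh(n)$.
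\end{proof}

\section{The case of no twins}\label{sec:tight}

We now find sets to contract away from the petals. Recall that a \emph{sunflower} is a family of sets in which all pairwise intersections are equal. By the sunflower lemma~\cite{ER60}, there is a computable number $g(p)$ with the following property: every family of sets of size at most $p$ that covers more than $g(p)$ elements contains a sunflower with $\nu(p)+2$ distinct members. We use the parameters
\[
s_{-1}=2,\qquad s_j=3s_{j-1}+g(s_{j-1})\quad(0\leq j\leq 4k),\qquad t=2s_{4k}.
\]
A part is \emph{marked} if it belongs to a petal of size at most $t$.

\subsection{Tight sets}

\begin{definition}[\bf tight set]
Let $0\leq j\leq 4k$. A set $A$ of unmarked parts is \emph{$j$-tight} if $s_j\leq|A|\leq t$, $\lambda(A)\leq j$, and every subset of $A$ with at least $s_{j-1}$ parts has order at least $j$.
\end{definition}

For the rest of the section we fix $j$, say \emph{tight} for $j$-tight, and put $a=s_{j-1}$. If $A$ is tight and $|X\cap A|\geq a$, then $\lambda(X\cap A)\geq\lambda(A)$. So submodularity gives
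\begin{equation}\label{eq:absorb}
\lambda(X\cup A)\leq\lambda(X).
\end{equation}
The next lemma, which is the main step of the section, shows that only few parts can be absorbed in this way at once.

\begin{lemma}\label{lem:few}
Let $\lambda(X)\leq 4k$ and $p\leq t$. Let $\mathcal{A}$ be a family of tight sets, each with at least $a$ parts in $X$ and at most $p$ parts outside $X$. Then $X\cup\bigcup\mathcal{A}$ has order at most $\lambda(X)$ and has at most $g(p)$ parts outside $X$.
\end{lemma}
\begin{proof}
The bound on the order follows by repeated use of~\eqref{eq:absorb}, and it holds for every subfamily of $\mathcal{A}$. Suppose that the sets $A\setminus X$, for $A\in\mathcal{A}$, cover more than $g(p)$ parts. Then they contain a sunflower with $\nu(p)+2$ members, of which at most one equals the common intersection. So we can choose members $R_0,R_1,\ldots,R_{\nu(p)}$ such that the sets $P_i=R_i\setminus R_0$, for $i\geq1$, are nonempty and disjoint. For every set $I$ of positive indices,
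\[
\bigcup_{i\in I}P_i=\Big(X\cup\bigcup_{i\in I}R_i\Big)\setminus(X\cup R_0)
\]
is a difference of two sets of order at most $4k$. By Lemma~\ref{lem:ramsey} some $P_i$ is abundant, so it contains a petal of size at most $t$. This is impossible, because tight sets contain no marked parts.
\end{proof}

The \emph{overlap graph} has the tight sets as its nodes, and two distinct nodes are adjacent if they share at least $a$ parts. The \emph{core} $A^\circ$ of a tight set $A$ consists of those parts of $A$ that lie in no tight set other than $A$ and its neighbours. For a set $I$ of nodes, let $U_I$ be their union. For a set $X$ of parts, let $X^+$ be the union of $X$ and all tight sets that have at least $a$ parts in $X$. Lemma~\ref{lem:few} with $p=t$ gives
\begin{equation}\label{eq:plus}
\lambda(X^+)\leq\lambda(X)\quad\text{and}\quad|X^+\setminus X|\leq g(t)\qquad\text{whenever }\lambda(X)\leq 4k.
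\end{equation}

\begin{lemma}\label{lem:overlap}
Let $\Delta=2^{t+g(t)}$, and let $I$ be a nonempty connected set of nodes of the overlap graph.
\begin{enumerate}[(i)]
\item Every core has at least $3a$ parts.
\item Every node has degree at most $\Delta$, and every part lies in at most $\Delta+1$ cores.
\item The set $U_I$ has order at most $4k$.
\item At most $2g(t)(\Delta+1)$ nodes are at distance exactly $2$ from $I$.
\item At most $g(t)$ parts of $U_I$ lie in tight sets at distance at least $2$ from $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $A$ be tight. Any other tight set that is not adjacent to $A$ has fewer than $a$ parts in $A$, and hence at least $a$ parts in $\overline A$. Lemma~\ref{lem:few} with $X=\overline A$ and $p=a$ gives $|A^\circ|\geq s_j-g(a)=3a$.

For (ii), every neighbour of $A$ is a subset of $A^+$, which has at most $t+g(t)$ parts. A part of $A^\circ$ lies only in $A$ and its neighbours.

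For (iii), add the nodes of $I$ one at a time, each adjacent to an earlier one, and use~\eqref{eq:absorb}.

For (iv), let $X=U_I$. A node at distance $1$ from $I$ is contained in $X^+$, so a node $B$ at distance $2$ is contained in $(X^+)^+$. The core of $B$ is nonempty and avoids $X$. By~\eqref{eq:plus}, the set $(X^+)^+\setminus X$ has at most $2g(t)$ parts, and by (ii) each of them lies in at most $\Delta+1$ cores.

For (v), the cores of these tight sets avoid $U_I$. So we may apply Lemma~\ref{lem:few} with $X=\overline{U_I}$ and $p=t$.
\end{proof}

For a connected component $O$ of the overlap graph, let $K(O)$ consist of the parts that lie in some node of $O$ and in no tight set outside $O$. These sets are pairwise disjoint, and $K(O)$ contains the core of every node of $O$. By Lemma~\ref{lem:overlap}(i) and (ii), the component $O$ has $\Oh(|K(O)|)$ nodes. In particular, the whole overlap graph has size $\Oh(n)$.

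\begin{lemma}\label{lem:anchor}
The set $K=K(O)$ has order at most $4k$, and the core of any node $A$ of $O$ is an anchor of $K$.
\end{lemma}
\begin{proof}
Let $U$ be the union of all nodes of $O$. Every tight set outside $O$ has its core in $\overline U$, and adding all these tight sets to $\overline U$ gives $\overline K$. So~\eqref{eq:absorb} yields $\lambda(K)\leq\lambda(U)\leq 4k$.

Now let $X$ contain a third of $A^\circ$. Then $X\cap K$ has at least $a$ parts in $A$. Starting from $X\cap K$, add first $A$ and then the other nodes of $O$, each adjacent to an earlier one. The result is $U$, so~\eqref{eq:absorb} gives $\lambda(X\cap K)\geq\lambda(U)\geq\lambda(K)$. By submodularity, $\lambda(X\cup K)\leq\lambda(X)$.
\end{proof}

\subsection{The shape of the overlap graph}

It remains to encode the sets $K(O)$. The following lemma uses only properties (ii) and (iv) of Lemma~\ref{lem:overlap}. An \emph{arc} of $\mathbb{Z}_h$ is a set of cyclically consecutive elements.

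\begin{lemma}\label{lem:shape}
Let $O$ be a component of the overlap graph, with $h$ nodes. In time $\Oh(h)$ one can compute, in an invariant way, one of the following:
\begin{enumerate}[(a)]
\item a nonempty bounded set of nodes, called \emph{roots};
\item an unordered pair of maps $\varphi\colon V(O)\to\mathbb{Z}_h$, each determined up to an additive constant. For each of them, the preimage of every arc differs in boundedly many nodes from a set that is either empty, or connected with boundedly many neighbours.
\end{enumerate}
\end{lemma}
\begin{proof}
We use auxiliary partitions of $V(O)$ that are not invariant. For $r\geq1$, choose a maximal set of \emph{centres} at pairwise distance more than $2r$. Assign each node to its nearest centre, breaking ties by a fixed ordering of the centres. Each resulting \emph{cell} is connected, contains the ball of radius $r$ around its centre, and is contained in the ball of radius $2r$. Let $O_r$ be the simple graph obtained by contracting the cells.

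Let $d=\Delta^2+1$, so that the cells of $O_1$ have at most $d$ nodes. A \emph{band} around a node $v$ is a sequence $V_{-5d},\ldots,V_{5d}$ of disjoint connected sets, each of at most $d$ nodes, such that:
\begin{itemize}
\item $v\in V_0$, and consecutive sets are joined by an edge;
\item for $|i|<5d$, all neighbours of $V_i$ outside $V_i$ lie in $V_{i-1}\cup V_{i+1}$.
\end{itemize}
A node is \emph{regular} if there is a band around it. This property is invariant. It can be tested in time $\Oh(1)$, since degrees are bounded.

\begin{claim}\label{cl:irregular}
Only boundedly many nodes are not regular.
\end{claim}
\begin{proof}
Let $b=2g(t)(\Delta+1)$. Take a connected set of cells of $O_1$, and let $I$ be their union. Every neighbouring cell contains a node at distance $1$ from $I$, while its centre is at distance at least $2$. As the cell is connected, it contains a node at distance exactly $2$. By Lemma~\ref{lem:overlap}(iv), every connected set in $O_1$ therefore has at most $b$ neighbours.

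It follows that $O_1$ has maximum degree at most $b$ and that its spanning trees have at most $b$ leaves. As is well known (see~\cite{KW91}), such a graph has boundedly many vertices of degree other than $2$. Indeed, it has at most $b$ vertices of degree at most $1$. Now take vertices of degree at least $3$ at pairwise distance at least $3$. Their stars are disjoint and extend to a spanning tree, which has more leaves than there are stars. So there are fewer than $b$ of them, and the degree bound limits the number of all vertices of degree at least $3$.

Suppose that the cell of $v$ is at distance more than $5d$ in $O_1$ from every cell of degree other than $2$. Then the cells around it form a band, unless $O_1$ is a cycle with at most $10d$ cells. Either way, boundedly many nodes remain.
\end{proof}

\begin{claim}\label{cl:cycle}
If all nodes are regular, then $O_d$ is a cycle.
\end{claim}
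\begin{proof}
Take a centre $z$ of $O_d$ and a band around it. A set $V_i$ that contains a centre has diameter less than $d$, so it lies in the cell of that centre. A node of $V_{2d+1}$ is within distance $2d$ of some centre, which must lie in $V_1\cup\ldots\cup V_{4d+1}$. Let $z^+\in V_u$ be the centre with the least positive index $u$. Similarly, let $z^-\in V_{u'}$ be the centre with the largest negative index.

Cells are connected, and every path leaving $V_{u'+1}\cup\ldots\cup V_{u-1}$ meets $V_{u'}$ or $V_u$. Hence the cell of $z$ lies strictly between $V_{u'}$ and $V_u$. For the same reason, $V_{u'}\cup\ldots\cup V_u$ meets only the cells of $z^-$, $z$ and $z^+$. The cell of $z^-$ avoids $V_0$ and $V_u$, so the connected set $V_0\cup\ldots\cup V_u$ meets only the cells of $z$ and $z^+$. These two cells are therefore adjacent, and by symmetry so are the cells of $z$ and $z^-$. Thus the connected graph $O_d$ is $2$-regular.
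\end{proof}

Let $\ell=\Delta^{2d+1}$, which bounds the size of a cell of $O_d$. If $h\leq 2\ell^2$, we take all nodes as roots. Otherwise, if some nodes are not regular, we take these as roots. In the remaining case we compute the cells $W_1,\ldots,W_L$ of $O_d$ in cyclic order. Note that $L\geq h/\ell>2\ell$.

Unroll the cycle to obtain an infinite covering graph $\widetilde O$ of $O$, with cells $\widetilde W_i$ for $i\in\mathbb{Z}$. This cover does not depend on the choice of the cells. To see this, fill in every cycle of $O$ of length at most $2\ell$ with a disc. No such cycle winds around $O_d$, and every cycle inside two consecutive cells is filled. Since the cells are connected, the closed walks that become contractible are exactly those of winding number zero. So $\widetilde O$ is the graph of the universal cover of this complex, which is defined from $O$ alone.

Choose one of the two ends of $\widetilde O$, and number the cells so that it is the end $i\to+\infty$. For a node $v$ of $\widetilde O$, delete the ball of radius $\ell$ around $v$ and take the component that contains the chosen end. Let $S(v)$ be the set of all nodes outside this component. If $v\in\widetilde W_i$, then the ball contains $\widetilde W_i$ and avoids all cells with index above $i+\ell$. So $S(v)$ contains all cells with index at most $i$, and avoids all cells with index above $i+\ell$. With $S_0=\bigcup_{i\leq0}\widetilde W_i$, define
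\[
\varphi(v)=|S(v)\setminus S_0|-|S_0\setminus S(v)|.
\]
We have $\varphi(v)-\varphi(v')=|S(v)\setminus S(v')|-|S(v')\setminus S(v)|$. So, up to a constant, $\varphi$ depends only on the cover and the end. One turn around the cycle adds $h$ to $\varphi$, and hence $\varphi$ induces a map $V(O)\to\mathbb{Z}_h$. An isomorphism between two components lifts to their covers and maps ends to ends. Therefore the pair of maps given by the two ends is invariant.

For $v\in W_i$ we have $\varphi(v)=|W_1|+\ldots+|W_i|+e(v)$, where $0\leq e(v)\leq\ell^2$ and $e(v)$ can be computed in time $\Oh(1)$. So the preimage of an arc differs in boundedly many nodes from the union of those cells $W_i$ for which $|W_1|+\ldots+|W_i|$ lies in the arc. This union is either empty, or connected with at most $2\ell$ neighbours.
\end{proof}

\subsection{Encoding the components}

\begin{theorem}\label{thm:tight}
For every $j\in\{0,\ldots,4k\}$, one can compute in time $\Oh(n)$ a reduction of $G$ that covers the cores of all $j$-tight sets.
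\end{theorem}
\begin{proof}
Tightness is a first-order property, and the overlap graph has size $\Oh(n)$. So we can construct it by Lemma~\ref{lem:mso}. The sets $K(O)$ are disjoint, form an invariant family, and have anchors by Lemma~\ref{lem:anchor}. Using one radix sort for all components, we also compute for each set $K(O)$ the ranks of its labels among the labels that occur in it.

Fix $K=K(O)$ and apply Lemma~\ref{lem:shape}. We show how to encode $K$ in time $\Oh(|K|)$. For a connected set $I$ of nodes of $O$, the set $K\cap U_I$ has order at most $8k$.

\paragraph*{Case 1: we obtain roots.} For a root $A$, let $I_i$ be the ball of radius $i$ around $A$ in $O$. Since $U_{I_{i+1}}\subseteq U_{I_i}^+$, the sets $K\cap U_{I_i}$ grow by at most $g(t)$ parts per step. They have bounded order and exhaust $K$. So the first of them and the nonempty differences between consecutive ones form a chain, which also gives a summary of $K$.

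For an ordering $o$ of the classes of $K$, colour the vertices accordingly and apply Lemma~\ref{lem:chain} to the chain of every root. Let $\code(K,o)$ be the least of the resulting words. It is invariant because the set of roots is.

\paragraph*{Case 2: we obtain two maps.} Let $\varphi$ be one of them. For a part $P\in K$, let $\Phi(P)\subseteq\mathbb{Z}_h$ be the set of values $\varphi(A)$ over all tight sets $A$ that contain $P$. For an arc $J$, let $K_J$ consist of the parts $P\in K$ for which $\Phi(P)$ meets $J$. By Lemma~\ref{lem:shape}(b), the set $K_J$ differs in boundedly many parts from $K\cap U_I$, where $I$ is either empty, or connected with boundedly many neighbours. Every part has order at most $2k$, so $K_J$ has bounded order. Moreover, by Lemma~\ref{lem:overlap}(v), only boundedly many parts of $U_I$ lie in a node outside $I$. Hence
\begin{equation}\label{eq:shared}
|K_J\cap K_{\mathbb{Z}_h\setminus J}|=\Oh(1).
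\end{equation}

Let $Z$ be the set of parts $P\in K$ for which $\Phi(P)$ is not contained in any arc with at most $h/2$ elements. Applying~\eqref{eq:shared} to three such arcs that partition $\mathbb{Z}_h$ shows that $Z$ is bounded. For any other part $P\in K$, there is a unique shortest arc containing $\Phi(P)$, and we assign $P$ to its first element. The parts assigned to one element form a bounded block. The parts assigned to the elements of an arc $J$ form a subset of $K_J$, and every part of $K_J$ that is missing from it lies in $Z$ or in $K_{\mathbb{Z}_h\setminus J}$. By~\eqref{eq:shared}, this subset has bounded order. So the nonempty blocks form a ring on $K\setminus Z$, and we also obtain a summary of $K$.

Fix an ordering $o$ of the classes of $K$ and an ordering of $V(Z)$. A class of $K\setminus Z$ is specified by a class of $K$ and a set of neighbours in $V(Z)$. We order the classes of $K\setminus Z$ lexicographically by these data, and this defines the colours of the ring. Replace the labels by their ranks and select a block by Lemma~\ref{lem:ring}. Then restore the labels, and form the chain that starts with $Z$ and continues around the ring from the selected block. If $Z$ or the ring is empty, we leave it out. Applying Lemma~\ref{lem:chain} to this chain gives an encoding of $G[K,o]$. Let $\code(K,o)$ be the least word obtained over both maps $\varphi$ and all orderings of $V(Z)$.

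To check invariance, take an isomorphism $\psi\colon G\to G'$ and make choices in $G$ and $G'$ that correspond under $\psi$. The two rings are then isomorphic, and equal colours and equal ranks have the same meaning in both. By Lemma~\ref{lem:ring}, some isomorphism of the rings matches the selected blocks. We extend it by $\psi$ on $V(Z)$. The colours of the ring determine both the edges to $V(Z)$ and the classes of $K$, so the extension is an equivalence of the two chains. Hence their words are equal.
\end{proof}

\section{Canonization}\label{sec:canon}

We first show that one round of contractions removes a constant fraction of the parts and keeps the graph presented. Iterating then gives the main theorem.

\subsection{Reducing the number of parts}

\begin{lemma}\label{lem:progress}
There is a number $\varepsilon>0$, computable from $k$, with the following property. Given a presented decorated graph with $n\geq t$ parts, one can compute in time $\Oh(n)$ a reduction that covers at least $\varepsilon n$ parts.
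\end{lemma}
\begin{proof}
Compute the reductions of Theorem~\ref{thm:twins} for $p=1,\ldots,t$ and those of Theorem~\ref{thm:tight} for $j=0,\ldots,4k$. Return the first one in this list that covers the largest number of parts. This choice is invariant. It remains to show that some reduction in the list is large.

Let $s=s_{4k}$, so that $t=2s$. In the decomposition, repeatedly choose a lowest node with at least $s$ remaining leaves below it, and remove these leaves. This produces disjoint sets of sizes between $s$ and $t$, and leaves fewer than $s$ parts over. So there are at least $n/(2t)$ sets. The chosen nodes form a forest under the ancestor relation, and at least half of them have at most one child in this forest. The set removed at such a node consists of all leaves below it, except possibly those below one other node. Hence we have at least $n/(4t)$ disjoint sets of order at most $4k$, each of size between $s$ and $t$.

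If at least $n/(8t)$ parts are marked, then for some $p\leq t$ the petals of size $p$ cover at least $n/(8t^2)$ parts, and we are done. Otherwise at least $n/(8t)$ of our sets contain no marked part. For each such set, take the least $j\geq0$ for which it has a subset of size at least $s_j$ and order at most $j$. Then $j\leq4k$, and by the minimality of $j$ this subset is $j$-tight. So for some $j$ there are at least $n/(8t(4k+1))$ disjoint $j$-tight sets. Their cores are nonempty and are covered by the corresponding reduction.
\end{proof}

The next lemma is a variant of the argument used for titanic sets in~\cite{GM10,HO08}.

\begin{lemma}\label{lem:width}
Given a presented decorated graph $G$ and a reduction $\K$, one can compute a presentation of $G/\K$ in time $\Oh(n)$.
\end{lemma}
\begin{proof}
Let $T$ be the decomposition of $G$, and let $K\in\K$ have anchor $A$. Take a lowest node of $T$ with more than two thirds of $A$ below it. The edge $e_K$ to the child with more parts of $A$ has at least a third of $A$ on each side. We find it with boundedly many queries for lowest common ancestors. Since $|A|\geq4$, both sides $X$ and $\overline X$ of $e_K$ have at least two parts, and so they have order at most $k$. By the definition of an anchor, so do $X\cup K$ and $\overline X\cup K$. Their intersection is $K$. Thus $\lambda(K)\leq2k$, and the new part has at most $4^k$ vertices.

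For every $K$, subdivide $e_K$ and attach a new leaf representing $K$. Then delete the leaves of the parts covered by the reduction, delete subtrees that contain no part, and suppress nodes with one child. We check that the resulting tree is a decomposition.

The edges to new leaves have sides of order at most $2k$. An old edge with a single part on one side was not subdivided, so it disappears or still has that single part as a side. Every other edge comes from an old edge $e$ whose sides have order at most $k$. Its new sides arise by moving every $K$ entirely to the side where its leaf was attached. That side of $e$ contains a side of $e_K$, and hence a third of the anchor of $K$. We make these moves one at a time. The sets $K$ are disjoint, so a move does not affect the other anchors. By the definition of an anchor, no move increases the order.

Finally, we take the classes as groups. The annotations are computed from the leaves upwards by merging summaries, using Lemma~\ref{lem:summary} in $G$.
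\end{proof}

\subsection{Constructing a canonical word}

\begin{theorem}[Theorem~\ref{thm:main}, for decorated graphs]\label{thm:decorated}
Given a presented decorated graph $G$ with $n$ parts, one can compute in time $\Oh(n)$ an encoding of $G$ whose word depends only on $k$ and the isomorphism type of $G$.
\end{theorem}
\begin{proof}
If $n<t$, try all orderings of $V(G)$ and take the least explicit description. Otherwise compute a reduction $\K$ by Lemma~\ref{lem:progress}, and a presentation of $G/\K$ by Lemma~\ref{lem:width}. Encode $G/\K$ recursively, and obtain an encoding of $G$ by Lemma~\ref{lem:contract}(iii). By Lemma~\ref{lem:contract}(i), isomorphic inputs give the same dictionary and isomorphic contracted graphs. By induction, they give the same word.

Every set of the reduction contains an anchor, so it has at least four parts. Hence $G/\K$ has at most $(1-\varepsilon/2)n$ parts. It is presented with the same $k$, and its labels are linear in its own number of parts. So the cost of each round is linear in the current number of parts, with a constant that does not change between rounds. These costs form a geometric series with sum $\Oh(n)$.
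\end{proof}

A $k$-expression yields a presented decorated graph in linear time, and all constants and formulas above are computable from $k$. This proves Theorem~\ref{thm:main}.

\subsection{Corollaries of Theorem~\ref{thm:main}}\label{sec:cors}

The ordering of Theorem~\ref{thm:main} is canonical, because isomorphic graphs receive the same word and the word determines the ordered graph. Two graphs are isomorphic exactly when their words are equal.

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
In time $f(k)\cdot n$, the algorithm of Bodlaender~\cite{Bodlaender96} finds a tree decomposition of width at most $k$ or reports that none exists. The standard construction~\cite{CO00,CR05} turns such a decomposition into a $(2^{k+1}+1)$-expression, in linear time for fixed $k$. We apply Theorem~\ref{thm:main} to this expression.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rw}]
In time $f(k)\cdot n^{1+o(1)}+\Oh(m)$, the algorithm of Korhonen and Soko\l{}owski~\cite{KS24} reports that the rank-width of $G$ exceeds $k$ or returns a $(2^{k+1}-1)$-expression of $G$. In the first case the clique-width also exceeds $k$~\cite{OS06}. In the second case we apply Theorem~\ref{thm:main}.
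\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that canonization takes linear time on graphs of bounded treewidth, and on graphs of bounded clique-width once an expression is known. A linear-time approximation algorithm for rank-width would remove the factor $n^{o(1)}$ from Theorem~\ref{thm:rw}.

The main weakness of the algorithm is its dependence on $k$. The numbers $s_j$ arise from $4k+1$ nested applications of Ramsey's theorem, so they form a tower of exponentials whose height grows with $k$. Can linear time be combined with a factor $2^{\mathrm{poly}(k)}$, as in~\cite{LPPS17,GNSW20}, at least for treewidth?

It is also natural to ask for a linear-time isomorphism test for every class of graphs with an excluded minor. This would be a common generalization of Theorem~\ref{thm:tw} and the theorem of Hopcroft and Wong. Our reductions make no progress inside a large grid, and the corresponding periodic structures include cylinders and tori as well as rings.

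\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:summary}]
We first show how to find, in time $\Oh(1)$, the adjacency of two vertices $u,v$ and the number $|N(u)\cap N(v)|$. The case $u=v$ is allowed.

Consider a finite automaton that reads the annotated tree from the leaves upwards, with three vertices $u,v,w$ distinguished. Its state at a node records which of the three lie below the node, their groups, and the adjacencies between them. Fix $u$ and $v$. For a node $z$, let $\mathbf{y}_z$ be the vector that counts, for each state, the choices of $w$ that lead to this state. The choices are the vertices below $z$, together with the option of not placing $w$ there at all. The vector of an inner node is a bilinear function of the vectors of its children, and this function depends only on the annotation. Both answers can be read from the vector of the root.

Precompute for every node the vector $\mathbf{y}^0_z$ that arises when neither $u$ nor $v$ lies below it. For a node $z$ with sibling $z'$, let $M_z$ be the matrix that maps the vector of $z$ to the vector of its parent when $z'$ has the vector $\mathbf{y}^0_{z'}$. A query then needs the lowest common ancestor of the leaves of $u$ and $v$, and the products of the matrices $M_z$ along at most three upward paths. These products have bounded dimension, and their entries are counts of size $\Oh(n)$.

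To obtain the products in constant time, partition the tree into $\Oh(n/\log n)$ connected clusters, each with at most $\delta\log n$ nodes and at most two clusters directly below it~\cite{Frederickson97}. Here $\delta>0$ is chosen so small, in terms of $k$, that there are $\Oh(\sqrt n)$ possible annotated shapes of clusters. (If $\delta\log n<1$, then $n$ is bounded and there is nothing to prove.) The product along a path inside a cluster is a polynomial of degree at most two in the vectors $\mathbf{y}^0$ at the tops of the clusters directly below. Its coefficients depend only on the shape and on the ends of the path, so we can tabulate them in time $\Oh(n)$.

In the tree of clusters, give each edge the product along the path between the tops of its two clusters. Take a centroid decomposition of this tree. For each cluster and each of its $\Oh(\log n)$ centroids, store the product along the path between them, provided that one is an ancestor of the other. This takes time $\Oh(n)$. Every upward path of clusters splits into two stored paths at a centroid, which is a lowest common ancestor in the centroid decomposition. So every product that we need is obtained from boundedly many stored or tabulated ones.

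A summary of $X$ consists of a representative and the size of each class, the number $|N(u)\cap C|$ for each representative $u$ and class $C$, and the number $|N(u)\cap N(v)\cap V(X)|$ for all representatives $u,v$. For a single vertex these data are trivial, and the summary of a part is obtained by merging its vertices one at a time. So it suffices to describe the merging of two disjoint vertex sets $X$ and $Y$.

The adjacency between a class of $X$ and a class of $Y$ is that of their representatives. This gives $|N(u)\cap C|$ when $u$ and $C$ come from different sets, as this number is $0$ or $|C|$. If $v$ is a representative of $Y$, then $N(v)\cap X$ is a union of classes of $X$. Hence $|N(u)\cap N(v)\cap X|$ is a sum of known numbers for every representative $u$, and the same holds with $X$ and $Y$ exchanged. We thus know $|N(u)\cap N(v)\cap(X\cup Y)|$ for all pairs of representatives. Subtracting it from $|N(u)\cap N(v)|$ gives the number $\gamma(u,v)$ of common neighbours outside $X\cup Y$. The vertices $u$ and $v$ lie in the same class of $X\cup Y$ if and only if $\gamma(u,u)=\gamma(u,v)=\gamma(v,v)$. We merge the classes accordingly, keep one representative of each, and add up the counts.
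\end{proof}

\end{document}
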